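\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,esint}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\B}{\mathrm B}
\newcommand{\WW}{\mathrm W}
\newcommand{\LL}{\mathrm L}
\newcommand{\CC}{\mathrm C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pas}{\mathrm{pas}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\car}{\mathrm{car}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypotheses}
\numberwithin{equation}{section}

\begin{document}

\title[Singular strong local minimisers]{Failure of partial regularity for strong local minimisers of polyconvex integrands}
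\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kristensen and Taheri proved that a $\WW^{1,q}$-local minimiser of a strongly quasiconvex functional is regular outside a closed null set, provided it is known beforehand to lie in $\WW^{1,q}_{\loc}$. We show that this hypothesis cannot be removed. For every $n\ge2$ and $q>2$ we construct a smooth strongly polyconvex integrand with bounded second derivatives, and a strict $\WW^{1,q}$-local minimiser whose singular set has nearly full measure. We also prove that the hypothesis is superfluous when $F'$ satisfies a mild coercivity condition, which holds for asymptotically homogeneous integrands.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns local minimisers of
\begin{equation}\label{eq:F}
\mathcal F(w)=\int_\Omega F(\nabla w)\dd x,
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, $w\colon\Omega\to\R^N$, and $F$ is strongly quasiconvex. How regular a solution of the Euler--Lagrange system must be depends on the class of competitors against which it minimises.

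Absolute minimisers are of class $\CC^{1,\alpha}$ outside a closed null set, by the theorems of \textsc{Evans} \cite{Ev} and \textsc{Acerbi \& Fusco} \cite{AF87}. Under a natural bound on $F''$ this set has Hausdorff dimension less than $n$, as recently shown by \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS}. It need not be empty: see \cite{SY,MoSa} for convex examples, and \textsc{Guerra \& Tione} \cite{GT} for a polyconvex one in the plane. At the other extreme, \textsc{M\"uller \& \v Sver\'ak} \cite{MS} and \textsc{Sz\'ekelyhidi} \cite{Sz} found Lipschitz solutions which are nowhere $\CC^1$, and \textsc{Kristensen \& Taheri} \cite{KT} showed that such solutions can be weak local minimisers.

Between the two lie the strong local minimisers. If $F$ has $p$-growth and $p\le q<\infty$, we call $u\in\WW^{1,p}(\Omega,\R^N)$ a \emph{$\WW^{1,q}$-local minimiser} if there is $\delta_0>0$ such that $\mathcal F(u)\le\mathcal F(u+\xi)$ for all $\xi\in\WW^{1,q}_0(\Omega,\R^N)$ with $\|\nabla\xi\|_{\LL^q}<\delta_0$. The main theorem of \cite{KT} asserts that these are partially regular, under the additional hypothesis
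\begin{equation}\label{eq:KT}
u\in\WW^{1,q}_{\loc}(\Omega,\R^N).
\end{equation}
This was extended in \cite{CN,SS,CC17,CC21}, and to higher-order functionals with Orlicz growth by \textsc{Irving} \cite{Ir}. For $q>p$ it has remained open whether \eqref{eq:KT} is needed; the question is recorded in \cite[Section 1]{CC21} and \cite[Remark 4.3]{Ir}. We answer it here.

\subsection{Hypotheses and main results}

The setting of \cite{KT} is the following.

\begin{hyp}\label{hyp}
Let $n\ge2$, $p\ge2$, and let $F\colon\R^{N\times n}\to\R$ satisfy, for some $\nu,K>0$:
\begin{enumerate}[label=(H\arabic*),start=0]
\item $F$ is of class $\CC^2$;
\item $|F(z)|\le K(1+|z|^p)$ for all $z$;
\item $\int F(z+\nabla\xi)-F(z)\dd x\ge\nu\int|\nabla\xi|^2+|\nabla\xi|^p\dd x$ for all $z$ and all $\xi\in\CC_c^\infty(\R^n,\R^N)$.
\end{enumerate}
\end{hyp}

Our main result shows that partial regularity fails without \eqref{eq:KT}, in every dimension and for every $q>p=2$.

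\begin{thm}[Failure of partial regularity]\label{thm:main}
Let $n\ge2$, $2<q<\infty$ and $2\le s<\min\{q,\frac{2n}{n-1}\}$. Let $\Omega\subset\R^n$ be a bounded domain, and let $\Sigma\subset\Omega$ be non-empty, compact and nowhere dense. Then there exist $N\in\mathbb N$, $\nu,\delta_0>0$, $F\in\CC^\infty(\R^{N\times n})$ and $u\in\WW^{1,s}(\Omega,\R^N)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $F''$ is bounded and $F-\nu|\cdot|^2$ is polyconvex. In particular Hypotheses \ref{hyp} hold with $p=2$.
\item For all $\xi\in\WW^{1,q}_0(\Omega,\R^N)$ with $\|\nabla\xi\|_{\LL^q}<\delta_0$,
\[
\mathcal F(u+\xi)\ge\mathcal F(u)+\frac\nu2\int_\Omega|\nabla\xi|^2\dd x.
\]
\item There is a null set $\mathcal C$ such that $\Sigma\cup\mathcal C$ is a compact subset of $\Omega$, $u$ is smooth on $\overline\Omega\setminus(\Sigma\cup\mathcal C)$, and $\nabla u$ is essentially unbounded near every point of $\Sigma\cup\mathcal C$. If $n\ge3$, then so is $u$.
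\end{enumerate}
\end{thm}

Taking for $\Sigma$ a fat Cantor set, the regular set of $u$ can have arbitrarily small measure. For $q\le\frac{2n}{n-1}$ the theorem also shows that the exponent in \eqref{eq:KT} cannot be lowered at all. The target dimension $N$ is large, and we do not estimate it. The regular set in our example is dense, and we do not decide whether it can be empty.

Our second result identifies a property that any such integrand must lack. Consider the condition
\begin{enumerate}[label=(H\arabic*),start=3]
\item there are $\nu,K>0$ such that $\int_{\B}F'(\nabla\xi):\nabla\xi\dd x\ge\nu\int_{\B}|\nabla\xi|^p\dd x-K|\B|$ for all balls $\B$ and all $\xi\in\WW^{1,p}_0(\B,\R^N)$.
\end{enumerate}

\begin{thm}[Partial regularity without higher integrability]\label{thm:pos}
Let $F$ satisfy Hypotheses \ref{hyp} and (H3), and let $p\le q<\infty$. Then every $\WW^{1,q}$-local minimiser $u\in\WW^{1,p}(\Omega,\R^N)$ is of class $\CC^{1,\alpha}$, for all $\alpha<1$, in an open set of full measure. Condition (H3) follows from Hypotheses \ref{hyp} in each of the following cases:
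\begin{enumerate}[label=(\roman*)]
\item $F'(z):z-pF(z)=o(|z|^p)$ as $|z|\to\infty$;
\item $n=N=p=2$ and $F-\nu|\cdot|^2$ is polyconvex for some $\nu>0$.
\end{enumerate}
\end{thm}

The mechanism behind Theorem \ref{thm:main} is as follows. Moving a singularity at which $\nabla u\notin\LL^q$ is not a small perturbation in $\WW^{1,q}$. Such singularities are therefore pinned, and can carry a force in the sense of inner variations. Opposite forces defeat the identity on which the uniqueness theorems of \textsc{Knops \& Stuart} \cite{KS} and \textsc{Taheri} \cite{Ta} rest. They can thus sustain bubbles of arbitrarily small energy, which we let accumulate at $\Sigma$. There is a loose analogy with the discontinuous harmonic maps of \textsc{Rivi\`ere} \cite{Ri}.

As in \cite{SY,MoSa,GT}, we write down the map first, and then obtain $F$ by extending prescribed values and derivatives from the range of $\nabla u$. The idea of stiffening $F$ near this range to gain local minimality comes from \cite[Section 7]{KT}. Each bubble is a binary tree of cells. We need a two-point inequality valid across all cells of all trees, and a Hardy-type inequality along the branches which expresses the pinning.

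\section{Preliminaries}

\subsection{Notation}

We write $\M=\R^{N\times n}$, with inner product $z:w$, and $\B_r=\B_r(0)$. Repeated coordinate indices are summed. A \emph{null Lagrangian} will mean a linear combination of $2\times2$ minors. A real-valued function on $\M$ is \emph{polyconvex} if it is a convex function of the minors. Polyconvexity is preserved by translations, averages and finite-valued suprema, and it implies quasiconvexity and rank-one convexity \cite{Da}.

\subsection{Some null Lagrangians}

On $\R^{n\times n}$ we use the null Lagrangian $\mathsf m(A)=(\tr A)^2-\tr(A^2)$. On the space $L$ of symmetric trace-free matrices we have $-\mathsf m(A)=|A|^2$. For a scalar function $a$ on $\R^n$,
\begin{equation}\label{eq:m}
\mathsf m\big(\nabla(aX)\big)=(n-1)\,a\,(na+2X\cdot\nabla a).
\end{equation}
Let $Q(X)=(X_aX_b)_{a,b}\in\R^{n^2}$. Applying \eqref{eq:m} to the maps $X_bX$ and summing over $b$, we obtain a null Lagrangian $\mathsf n$ on $\R^{n^2\times n}$ with
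\begin{equation}\label{eq:n}
\mathsf n(\nabla Q(X))=|X|^2.
\end{equation}

\begin{lem}\label{lem:switch}
For $\delta,\eps\in(0,1)$ there is $f\in\CC_c^\infty(\B_\delta,\R^n)$ with $f(X)=X$ near $0$ such that, everywhere on $\R^n$,
\[
\mathsf m(\Id-\theta\nabla f)\ge(1-\theta)^2\quad(0\le\theta\le1),\qquad
\mathsf m(\Id-\theta\nabla f)\ge-\eps^2\theta^2\quad(\theta\ge0).
\]
\end{lem}

\begin{proof}
Take $f=a(|X|)X$, where $a$ is a logarithmic cut-off with $0\le a\le1$ and $-\eps\le ra'(r)\le0$. With $h=1-\theta a$, formula \eqref{eq:m} gives $\mathsf m(\Id-\theta\nabla f)=(n-1)h(nh+2\theta|ra'|)$. If $\theta\le1$ then $h\ge1-\theta$, which gives the first bound. Minimising over $h\in\R$ gives the second.
\end{proof}

\subsection{Stress fields}

For a matrix field $P$ put $(\dv P)_k=\partial_iP_{ik}$, and define the $\R^{n^2\times n}$-valued field
\[
\Theta[P]^{ab}_j=\partial_aP_{jb}-\delta_{aj}\partial_iP_{ib}.
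\]
Its rows are divergence free. Since $\partial_k\partial_jQ^{ab}=\delta_{ja}\delta_{kb}+\delta_{jb}\delta_{ka}$, we also have
\begin{equation}\label{eq:Theta}
\Theta[P]:\partial_k\nabla Q=\partial_k\tr P-n(\dv P)_k.
\end{equation}

\begin{lem}\label{lem:P}
Let $O\subset\R^n$ be open and connected. Suppose $h\in\CC_c^\infty(O,\R^n)$ and $j\in\CC_c^\infty(O)$ satisfy $\int h=0$ and $\int j=-\int h\cdot X$. Then there is $P\in\CC_c^\infty(O,\R^{n\times n})$ with $\dv P=h$ and $\tr P=j$.
\end{lem}

\begin{proof}
Every function in $\CC_c^\infty(O)$ with zero integral is the divergence of a field in $\CC_c^\infty(O,\R^n)$. So we can solve $\dv P^0=h$, and integrating by parts gives $\int\tr P^0=\int j$. Now solve $\dv W=j-\tr P^0$, and set $P_{ik}=P^0_{ik}+(\delta_{ik}\dv W-\partial_kW_i)/(n-1)$.
\end{proof}

\subsection{A polyconvex extension result}

A smooth polyconvex extension theorem for compact manifolds is proved in \cite[Section 3]{GT}. We need a version for unbounded sets which preserves given lower bounds. Its proof borrows the use of paraboloids from \cite{ALM}, and the regularity of envelopes from \cite{BKK}.

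\begin{prop}\label{prop:ext}
Let $c>0$, and for each $x$ in some index set let $z_x,\sigma_x\in\M$, $J_x\in\R$ and a polyconvex function $S_x\in\CC^{1,1}(\M)$ be given. Assume that $S_x$ is smooth near $z_x$, that the $S_x'$ are uniformly Lipschitz, and that for all $x,y$,
\[
S_x(z_x)=J_x,\quad S_x'(z_x)=\sigma_x,\quad S_x(z_y)+c|z_y-z_x|^2\le J_y,\quad|\sigma_y-\sigma_x|\le C|z_y-z_x|.
\]
In particular $J$ and $\sigma$ are functions on $\widehat K=\{z_x\}$. Let $K\subset\widehat K$ be closed and non-empty. Assume that, near each of its points, $K$ is contained in a smooth embedded submanifold $\mathcal M\subset\widehat K$ on which $J$ and $\sigma$ are smooth.

Then there is $F\in\CC^\infty(\M)$ such that $F''$ is bounded, $F-\frac c8|\cdot|^2$ is polyconvex, and
\[
F(z_x)=J_x,\qquad F\ge S_x+\tfrac c8|\cdot-z_x|^2\qquad\text{whenever }z_x\in K.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} For $w=z_y$ put $T_w(z)=J_y+\sigma_y:(z-w)+C_0|z-w|^2$. At $w$, the function $S_x+\frac c2|\cdot-z_x|^2$ has value at most $J_y-\frac c2|w-z_x|^2$, and its gradient is within $C|w-z_x|$ of $\sigma_y$. By Young's inequality, for $C_0$ large,
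\begin{equation}\label{eq:ST}
S_x+\tfrac c2|\cdot-z_x|^2\le T_w\qquad\text{for all $x$ and all }w\in\widehat K.
\end{equation}
Since $T_{z_x}\le S_x+C|\cdot-z_x|^2$, we obtain for $w,w'\in\widehat K$
\begin{equation}\label{eq:TT}
T_w(z)\le T_{w'}(z)+C|z-w|^2,\qquad|T_w'-T_{w'}'|\le C|w-w'|.
\end{equation}

\emph{Step 2.} We find $G\in\CC^\infty(\M)$, with $G''$ bounded and $G=J$ on $K$, which is pointwise a convex combination of the $T_w$.

Near a point of $K$ let $\pi$ be the nearest-point projection onto $\mathcal M$, and consider the smooth function $T_{\pi(z)}(z)$. By \eqref{eq:TT} it differs from $T_w(z)$ by at most $C|z-w|^2$ for each nearby $w\in K$. Gluing these functions with a partition of unity gives a smooth function $G_0$ near $K$ with the same property. Hence $G_0=J$, $G_0'=\sigma$ and $|G_0''|\le C$ on $K$, and so $|G_0''|\le C+1$ on an open set $U\supset K$.

Let $\{\phi_j\}$ be a Whitney partition of unity on $\M\setminus K$ \cite[Chapter VI]{St}. Here $\phi_j$ is supported in a cube $W_j$ of diameter $d_j$ comparable to $\dist(W_j,K)$. Let $w_j\in K$ be nearest to $W_j$. Put $G_j=G_0$ if the convex hull of $W_j\cup\{w_j\}$ lies in $U$, and $G_j=T_{w_j}$ otherwise. By \eqref{eq:TT} and Taylor's theorem, $|\nabla^k(G_i-G_j)|\le Cd_j^{2-k}$ on $W_i\cap W_j$ for $k\le2$. So $G=\sum\phi_jG_j$ has bounded second derivatives. It agrees with $G_0$ near $K$, and thus extends smoothly to $\M$.

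\emph{Step 3.} Let $f$ be the largest polyconvex function below $g=G-\frac c4|\cdot|^2$. The function $\widehat S_x=S_x+\frac c4|\cdot-z_x|^2-\frac c4|\cdot|^2$ is polyconvex, and \eqref{eq:ST} gives $g-\widehat S_x\ge\frac c4|\cdot-z_x|^2$. In particular $f\ge\widehat S_x$.

If $z_x\in K$, then $g-\widehat S_x$ vanishes at $z_x$, is convex near $z_x$, and grows quadratically. It therefore lies above its tangent plane at every point close enough to $z_x$. Adding $\widehat S_x$ to these planes shows that $f=g$ near $K$.

For each $h\in\M$ the function $\frac12(f(\cdot+h)+f(\cdot-h))-C|h|^2$ is polyconvex and lies below $g$, hence below $f$. So the distributional Hessian of $f$ is bounded above. Its diagonal entries are non-negative by rank-one convexity. It is therefore bounded, and $f\in\CC^{1,1}(\M)$.

\emph{Step 4.} Choose a locally finite family of non-negative $\chi_i\in\CC_c^\infty(\M\setminus K)$ with $\sum\chi_i\le1$, and with $\sum\chi_i=1$ near every point where $f$ is not smooth. Let $f_i$ be the convolution of $f$ with an even mollifier, and put $e_i=f_i-f$. Since $f\in\CC^{1,1}$, we can take the mollification scales so small that
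\[
\sum\|\chi_i\|_{\CC^2}\|e_i\|_{\CC^1(\M)}\le\frac c{16},\qquad\sum\chi_i|e_i|\le\frac c8\dist^2(\cdot,K).
\]
Then $\tilde f=f+\sum\chi_ie_i$ is smooth and has bounded second derivatives.

For fixed $w\in\M$ the function $f_w=f+\sum\chi_i(w)e_i$ is polyconvex. The difference $\tilde f-f_w=\sum(\chi_i-\chi_i(w))e_i$ vanishes at $w$, and is within $\frac c8|\cdot-w|^2$ of an affine function. Hence $\tilde f+\frac c8|\cdot|^2$ is touched from below at every point by a polyconvex function, so it is polyconvex. The function $F=\tilde f+\frac c4|\cdot|^2$ has the required properties.
\end{proof}

\section{Construction of the singular local minimiser}

In this section we prove Theorem \ref{thm:main}. Decreasing $q$ only strengthens the statement, so we assume $s<q<\frac{2n}{n-1}$. Fix $\lambda\in(0,\frac1{100})$ so small that $\mu=\lambda^{-n/q}$ satisfies
\begin{equation}\label{eq:mu}
2^{n+1}\mu^s\lambda^n<1.
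\end{equation}
Note that $\mu^2\lambda^{n-1}\ge1$, and in particular $\mu\ge10$.

\subsection{Model cells}\label{sec:model}

There are two models, of types $\tau=0$ and $\tau=1$. Suppressing $\tau$ where convenient, put
\[
o_\pm=\mp\tfrac12\mathrm e_1,\qquad\lambda_-=-\lambda,\qquad\lambda_+=(\lambda^{n-1}+\tau\mu^{-2})^{\frac1{n-1}}\in[\lambda,2\lambda],\qquad\psi_\pm(X)=\frac{X-o_\pm}{\lambda_\pm}.
\]
Let $A_\tau(R,r)=\{|X|<R,\ |\psi_+(X)|>r,\ |\psi_-(X)|>r\}$. With $R_0=5$ and $R_1=2$, set
\[
E_\tau=A_\tau(R_\tau+\tfrac12,\tfrac32),\qquad\widetilde E_\tau=A_\tau(R_\tau+1,1).
\]

\emph{Energy and stress.} Fix an even function $b\in\CC_c^\infty(\{3<|X|<5\})$ with $\int b=1$, and let
\[
h_\tau=\Big(-\tau b+\sum_\pm\mu^2\lambda_\pm^{-1}\,b\circ\psi_\pm\Big)\mathrm e_1\in\CC_c^\infty(A_\tau(5,3),\R^n).
\]
By the choice of $\lambda_\pm$ we have $\int h_\tau=0$ and $\int h_\tau\cdot X=-\frac12\mu^2(\lambda_+^{n-1}+\lambda^{n-1})<0$. So we may pick $0\le j_\tau\in\CC_c^\infty(A_\tau(5,3))$, positive on $\overline{A_\tau(4,4)}$, with $\int j_\tau=-\int h_\tau\cdot X$. Let $P_\tau$ be given by Lemma \ref{lem:P} with $O=A_\tau(5,3)$. Fix also $\chi_\tau\in\CC_c^\infty(A_\tau(6,1))$ equal to $1$ on $A_\tau(5,3)$. We call $\chi_\tau Q$ the \emph{carrier}, since it will carry the stress.

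\emph{Passive components.} Fix $A_0\in L$ with $|A_0|=1$. The \emph{label} is a map $w_\tau\in\CC_c^\infty(\B_1,\R^n)$ with $\nabla w_\tau=a^\tau_\pm A_0$ on $\B_{1/8}(o_\pm)$, where $(a^0_+,a^0_-,a^1_+,a^1_-)=(1,2,3,4)$. It will record the ancestry of a cell.

The \emph{far field} is a map $\Phi\in\CC^\infty(\R^n,\R^{2n})$ which vanishes on $\B_1$ and equals $(X|X|^{-n},\partial_1(X|X|^{-n}))$ for $|X|\ge2$. For $|X|\ge2$ it is harmonic, and its gradient $\Gamma=(\Gamma^1,\Gamma^2)$ takes values in $L\times L$, with
\[
\Gamma^1=|X|^{-n}(\Id-n\,\omega\otimes\omega),\qquad\Gamma^2=\partial_1\Gamma^1,\qquad\omega=X/|X|.
\]
The map $\Gamma^1$ is an immersion which determines $X$ up to sign, and $\Gamma^2$ is odd and nowhere zero. So $\Gamma$ is an injective immersion on $\{|X|\ge2\}$.

From now on $c,C$ denote positive constants depending only on the objects chosen so far. Constants $c_*,C_*$ may also depend on the parameters $\Lambda_1,\Lambda_2>0$, $\delta\in(0,\lambda/4)$, $\eps\in(0,1)$ and $\ell\ge3$, which are fixed in Proposition \ref{prop:two}, and on the covering chosen next.

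\emph{Switches and probes.} Let $f$ be as in Lemma \ref{lem:switch}, and let $\delta'\in(0,\delta)$ be such that $f(X)=X$ on $\B_{\delta'}$. Cover $\overline{E_\tau}$ by finitely many balls $B_i=\B_{\delta'}(o_i)$, $i\in I_\tau$, with $o_i\in\overline{E_\tau}$ and $I_0\cap I_1=\emptyset$. Define the \emph{switch} $f_i=f(\cdot-o_i)$. Define the \emph{probe} $g_i\in\CC_c^\infty(\B_{2\delta}(o_i),\R^{n^2})$ by cutting off $Q(\cdot-o_i)$, so that $g_i=Q(\cdot-o_i)$ on $\B_\delta(o_i)$ and $|\nabla g_i|\le C\delta$. Both are supported in $\widetilde E_\tau$. Finally let
\[
U_\tau=\big(\chi_\tau Q,\ (f_i,g_i)_{i\in I_0\cup I_1}\big)\in\CC_c^\infty(A_\tau(6,1),\R^{N_0}),
\]
where the entries with $i\notin I_\tau$ are replaced by zero.

\subsection{The map}

A \emph{cell} $D$ has a type $\tau$, a level $m_D\in\mathbb N$, a centre $x_D$ and a signed scale $\rho_D\ne0$. We put
\[
t_D=\mu^{m_D},\qquad X_D(x)=\frac{x-x_D}{\rho_D},\qquad E_D=X_D^{-1}(E_\tau),\qquad\widetilde E_D=X_D^{-1}(\widetilde E_\tau).
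\]
Its two \emph{children} $D_\pm$ have type $1$, level $m_D+1$ and coordinates $X_{D_\pm}=\psi_\pm\circ X_D$. The balls $\{|X_{D_\pm}|\le6\}$ are disjoint, and lie in $\{|X_D-o_\pm|<\frac18\}$.

Choose disjoint closed balls $\overline{\B_{r_k}(x_k)}\subset\Omega\setminus\Sigma$ with $r_k\to0$, whose centres accumulate exactly at $\Sigma$. This is possible since $\Sigma$ is nowhere dense. The $k$th \emph{root} is the cell of type $0$ with centre $x_k$, level $m_k$ and scale $\rho_k=\lambda^{m_k}$. We denote its amplitude by $t_k$ and its coordinate by $X^k$.

We let $m_k$ increase so fast that $9\rho_k<r_k$, that $t_1$ and all ratios $t_{k+1}/t_k$ are large enough for Lemma \ref{lem:basic}(c) below, and that
\begin{equation}\label{eq:tail}
\|t_k\rho_k\Phi(X^k)\|_{\CC^2(\R^n\setminus\B_{r_k}(x_k))}\le2^{-k}.
\end{equation}
The last condition can be met because $\mu^m\lambda^{nm}\to0$. From now on $D$ ranges over the roots and all their descendants. Observe that
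\begin{equation}\label{eq:pin}
|\rho_D|\ge\lambda^{m_D},\qquad\text{that is,}\qquad t_D^q|\rho_D|^n\ge1.
\end{equation}
Let $\mathcal C$ be the set of points lying in infinitely many of the balls $\{|X_D|\le6\}$. It is a union of null Cantor sets, one for each root, and $\Sigma\cup\mathcal C$ is compact.

The target space is $\R^N=\R^n\times\R^{2n}\times(\R^{N_0})^\ell$, with the $\ell$ copies of $\R^{N_0}$ indexed by $\mathbb Z/\ell\mathbb Z$. Writing $[\,\cdot\,]_m$ for the inclusion into copy $m\bmod\ell$, and $\tau$ for the type of $D$, we define
\begin{gather*}
u=\sum_Dt_D\rho_D\,\big(w_\tau,\ (1-\tau)\Phi,\ [U_\tau]_{m_D}\big)(X_D),\\
J=\sum_Dt_D^2\,j_\tau(X_D),\qquad\sigma=\sum_Dt_D\,\big[\Theta[P_\tau](X_D)\big]_{m_D},
\end{gather*}
where $\Theta[P_\tau]$ is placed in the rows of the carrier. We will construct $F$ so that $F(\nabla u)=J$ and $F'(\nabla u)=\sigma$.

For $x\notin\mathcal C$ let $z_x$ be the sum of the termwise gradients in the series for $u$, and let $J_x=J(x)$ and $\sigma_x=\sigma(x)$. For $z\in\M$, let $z^{\far}$ denote the far-field rows, $z^{\pas}$ the label and far-field rows together, and $z^{\car}$ the rows of all the carriers. Put $\mathcal L=L\times L\times L$.

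If $x\notin\mathcal C$ and $|X^k(x)|<6$, the \emph{owner} of $x$ is the deepest cell $D$ with $|X_D(x)|<2$, or the $k$th root if there is none. We then put $t_x=t_D$. At all other points $t_x=0$. We call $x\notin\mathcal C$ \emph{deep} if $|X^k(x)|<4$ for some $k$, and we call $\{4\le|X^k|\le8\}$ the $k$th \emph{collar}.

The sets $X_D^{-1}(A_\tau(6,1))$ of two distinct cells meet only if these are parent and child. So each copy of $\R^{N_0}$ receives at most one non-zero term at any point. Also $\mu^{-1}t_D\le t_x\le\mu t_D$ on the set belonging to $D$.

\begin{lem}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item We have $u\in\WW^{1,s}_{\loc}(\R^n,\R^N)$ and $\nabla u(x)=z_x$ a.e., and $u$ is smooth off $\Sigma\cup\mathcal C$. Moreover $\sigma\in\LL^2$, and its rows are divergence free in the sense of distributions.
\item For all $x\notin\mathcal C$,
\[
0\le J_x\le Ct_x^2,\qquad|\sigma_x|+|z_x^{\car}|\le Ct_x,\qquad\dist^2(z_x^{\pas},\mathcal L)\le CJ_x.
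\]
If $t_x>0$ then $|z_x^{\pas}|\le Ct_x$, and if $x$ is deep then $J_x\ge ct_x^2$.
\item If $x$ is in the $k$th collar then $|z_x^{\far}|\ge ct_k$. Moreover there is $c_0>0$ such that, for such $x$ and every $y\notin\mathcal C$ which is not deep,
\[
|z_y^{\far}-z_x^{\far}|\ge2c_0t_k\min\{1,|x-y|/\rho_k\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Consider the cells of generation $j$ below the $k$th root. The gradient of their contribution to $u$, and their contribution to $\sigma$, have $\LL^s$ norm at most
\[
C_*(\mu^s\lambda^n)^{m_k/s}(2^{n+1}\mu^s\lambda^n)^{j/s}.
\]
This is summable in $j$ and $k$ by \eqref{eq:mu}. With \eqref{eq:tail} and Poincar\'e's inequality we obtain the stated integrability. Near a point outside $\Sigma\cup\mathcal C$, all but finitely many terms of $u$ are harmonic, and these converge uniformly. Each term of $\sigma$ is divergence free.

(b) The upper bounds for $J$, $\sigma$, $z^{\car}$ and $z^{\pas}$ follow from the supports of the terms, the geometric growth of $t_D$, and \eqref{eq:tail}. If $x$ is deep with owner $D$, then either $X_D\in\overline{A_\tau(4,4)}$, or $2\le|X_{D_\pm}|\le4$ for one child. In both cases $J_x\ge ct_D^2$. Finally $z_x^{\pas}\in\mathcal L$ unless $x$ is deep, which gives the distance bound.

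(c) By \eqref{eq:tail}, on $\B_{r_j}(x_j)$ the field $z^{\far}$ equals $t_j\nabla\Phi(X^j)$ up to an error which is bounded by $1$ and is $1$-Lipschitz. Outside these balls $|z^{\far}|\le1$. This gives the first bound. Put $X=X^k(x)$.

If $y\in\B_{r_k}(x_k)$, we use that $|\Gamma(X)-\Gamma(Y)|\ge c\min\{1,|X-Y|\}$ for $4\le|X|\le8$ and $|Y|\ge4$. This holds because $\Gamma$ is a nowhere vanishing injective immersion which tends to $0$ at infinity.

If $y$ lies in $\B_{r_j}(x_j)$ with $j<k$, or in none of the balls, then $|z_y^{\far}|$ is much smaller than $t_k$.

If $y\in\B_{r_j}(x_j)$ with $j>k$, put $Y=X^j(y)$. We may assume $|z_y^{\far}|\le Ct_k$, so that $t_j|Y|^{-n}\le Ct_k$. Then $t_j|\Gamma^2(Y)|\le Ct_k(t_k/t_j)^{1/n}$, which is much smaller than $t_k|\Gamma^2(X)|$.
\end{proof}

Next we describe the data near a single cell. Define
\[
\widehat U_\tau=\Big(U_\tau,\sum_\pm\mu\lambda_\pm U_1\circ\psi_\pm\Big),\quad
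\widehat J_\tau=j_\tau+\sum_\pm\mu^2j_1\circ\psi_\pm,\quad
\widehat\sigma_\tau=\Big(\Theta[P_\tau],\sum_\pm\mu\,\Theta[P_1]\circ\psi_\pm\Big),
\]
where both entries of $\widehat\sigma_\tau$ occupy carrier rows.

\begin{lem}\label{lem:local}
Let $D$ have type $\tau$ and level $m$. Put $t=t_D$, and let $x\in\widetilde E_D$ and $X=X_D(x)$.
\begin{enumerate}[label=(\alph*)]
\item We have $J_x=t^2\widehat J_\tau(X)$. In copies $m$ and $m+1$ we have $z_x=t\nabla\widehat U_\tau(X)$ and $\sigma_x=t\widehat\sigma_\tau(X)$, and $\sigma_x$ vanishes in all other rows. Moreover
\begin{equation}\label{eq:compat}
\partial_k\widehat J_\tau=\widehat\sigma_\tau:\partial_k\nabla\widehat U_\tau\quad\text{in }\widetilde E_\tau.
\end{equation}
\item We have $z_x^{\pas}\in t\,(\nabla w_\tau,(1-\tau)\nabla\Phi)(X)+\mathcal L$. The label rows of $z_x$ equal $\alpha_DA_0+t\nabla w_\tau(X)$, where $\alpha_D$ is a constant. Distinct cells $D,D'$ of level $m$ satisfy $|\alpha_D-\alpha_{D'}|\ge\frac12$.
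\item In the remaining copies, $z_x$ equals $t$ times one of five fixed smooth functions of $X$. If these functions differ for two cells $D,D'$ of level $m$, then $|\alpha_D-\alpha_{D'}|\ge t/(2\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
In $\widetilde E_D$ only $D$, its children and its parent contribute to the copies of $\R^{N_0}$. The parent contributes nothing to $J$ or $\sigma$, because $\widetilde E_1\subset\B_3$. This gives the formulas in (a).

The carrier equals $Q$ on the support of $P_\tau$. So by \eqref{eq:Theta}, the identity \eqref{eq:compat} is equivalent to
\[
h_\tau+\sum_\pm\mu^2\lambda_\pm^{-1}h_1\circ\psi_\pm=0\quad\text{in }\widetilde E_\tau.
\]
This holds because there $\tau b=0$ and $h_1\circ\psi_\pm=-(b\circ\psi_\pm)\mathrm e_1$.

The labels of the ancestors of $D$ contribute $\alpha_DA_0$, where $\alpha_D=\sum_{j<m}a_j\mu^j$. Here $a_j\in\{1,2,3,4\}$ records the type of the ancestor of level $j$ and the child chosen, and $a_j=0$ below the level of the root. Since the roots have distinct levels, these digits determine $D$ among the cells of level $m$. As $\mu\ge10$, two expansions whose highest differing digit is $a_j$ differ by at least $\mu^j/2$. Finally, the parent's contribution to $z_x$, as a function of $X$, is determined by $a_{m-1}$. This proves (b) and (c).
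\end{proof}

\subsection{A two-point inequality}

A \emph{state} is either a point $x\in\R^n\setminus\mathcal C$, or a \emph{virtual state}. By the latter we mean an element $\zeta\in L\times L$ with $|\zeta-z_x^{\far}|\ge c_0t_x$ for all collar points $x$. To a virtual state $y=\zeta$ we assign the matrix $z_y$ whose far-field rows are $\zeta$ and whose other rows vanish, and we put $J_y=t_y=0$ and $\sigma_y=0$. Virtual states are needed only to make $F$ smooth.

A state is \emph{outer} if it is virtual, or if it is a point with $|X^k|\ge5$ for all $k$. At outer states $J_x=0$ and $\sigma_x=0$.

Let $\mathsf p(z)$ be the sum of $-\mathsf m$ over the three $n\times n$ blocks of $z^{\pas}$. Then
\begin{equation}\label{eq:p}
\mathsf p(z)\ge\tfrac12|z^{\pas}|^2-C\dist^2(z^{\pas},\mathcal L).
\end{equation}
Given states $x,y$, we write $\Delta=z_y-z_x$. By Lemma \ref{lem:basic}(b) we can fix $\kappa=c>0$ such that, for all states,
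\begin{equation}\label{eq:kappa}
\kappa\mathsf p(\Delta)\ge\tfrac\kappa2|\Delta^{\pas}|^2-\tfrac12(J_x+J_y).
\end{equation}

For a cell $D$ of type $\tau$ and $i\in I_\tau$, put
\[
\mathcal N_{D,i}(z)=\Lambda_1\mathsf m(z^{f_i})+\Lambda_2\mathsf n(z^{g_i}),
\]
where $z^{f_i}$ and $z^{g_i}$ are the rows of the $i$th switch and probe in copy $m_D$. We call a null Lagrangian $\mathcal N$ \emph{admissible} at $x$ in the following two cases.
\begin{enumerate}[label=(\Roman*)]
\item $x$ is outer and $\mathcal N=\kappa\mathsf p$. Here we say that $y$ is \emph{near} $x$ if both lie in the collar of the same root $D$ and $|x-y|\le\rho_D$. We then put $X=X_D(x)$ and $Y=X_D(y)$.
\item $X=X_D(x)\in B_i$ and $\mathcal N=\kappa\mathsf p+\mathcal N_{D,i}$. Here we say that $y$ is \emph{near} $x$ if $Y=X_{D'}(y)\in\B_\delta(o_i)$ for a cell $D'$ of the same level and type as $D$.
\end{enumerate}
Every state has an admissible $\mathcal N$, since a point which is not outer lies in $E_D$ for its owner $D$. For a given choice of $\mathcal N$, define
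\begin{gather*}
R(x,y)=J_y-J_x-\sigma_x:\Delta+\mathcal N(\Delta),\\
d(x,y)=|\Delta^{\pas}|+\begin{cases}t_D|X-Y|&\text{if $y$ is near $x$,}\\ t_x+t_y&\text{otherwise.}\end{cases}
\end{gather*}

\begin{prop}\label{prop:two}
The parameters $\Lambda_1,\Lambda_2,\delta,\eps,\ell$ can be chosen so that, for all states $x,y$ and every $\mathcal N$ admissible at $x$,
\[
R(x,y)\ge c_*|\Delta|^2,\qquad|\sigma_y-\sigma_x|+d(x,y)\le C_*|\Delta|.
\]
\end{prop}

\begin{proof}
We first note that
\begin{equation}\label{eq:upper}
|\Delta|+|\sigma_y-\sigma_x|\le C_*d.
\end{equation}
If $y$ is not near $x$, this holds because $\sigma_x$ and the non-passive rows of $z_x$ are bounded by $C_*t_x$, and likewise at $y$. If $y$ is near $x$ in case (I), it follows from the smoothness of $U_0$ and $P_0$. In case (II) it follows from Lemma \ref{lem:local}; when the functions in part (c) of that lemma differ, part (b) gives $t_D\le Cd$.

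It now suffices to prove that
\begin{equation}\label{eq:lower}
R(x,y)\ge c\,d^2.
\end{equation}
Indeed, then also $R(y,x)\ge0$ for any choice admissible at $y$, and so
\[
c\,d^2\le R(x,y)+R(y,x)\le|\sigma_y-\sigma_x||\Delta|+C_*|\Delta|^2\le C_*d|\Delta|.
\]
Together with \eqref{eq:upper}, this gives both assertions.

\emph{Case (I).} By \eqref{eq:kappa} we have $R\ge\frac12J_y+\frac\kappa2|\Delta^{\pas}|^2$. If $y$ is near $x$, then Lemma \ref{lem:basic}(c) gives \eqref{eq:lower}. Otherwise we must show that
\[
t_x^2+t_y^2\le C(J_y+|\Delta^{\pas}|^2).
\]
Suppose $y$ is deep. Then $t_y^2\le CJ_y$, and if $t_x>0$ then $ct_x\le|z_x^{\far}|\le|\Delta^{\pas}|+Ct_y$.

Suppose $y$ is not deep. If one of the two states has $t>0$, then it lies in some collar, say the $k$th, and has $|X^k|<6$. The other state is then virtual, or is a point which is not deep and lies at distance more than $\rho_k$. In both cases $|\Delta^{\pas}|\ge c_0t_k$, as required.

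\emph{Case (II), $y$ near $x$.} Put $t=t_D$. The segment from $X$ to $Y$ lies in $\widetilde E_\tau$. So Lemma \ref{lem:local}(a) and Taylor's theorem give
\[
|J_y-J_x-\sigma_x:\Delta|\le Ct^2|X-Y|^2.
\]
This constant does not depend on the parameters, since only carrier rows are involved. By Lemma \ref{lem:local}(b) and \eqref{eq:p},
\[
\kappa\mathsf p(\Delta)\ge\tfrac\kappa2|\Delta^{\pas}|^2-Ct^2|X-Y|^2.
\]
Lemma \ref{lem:switch} with $\theta=1$ gives $\mathsf m(\Delta^{f_i})\ge0$, and \eqref{eq:n} gives $\mathsf n(\Delta^{g_i})=t^2|X-Y|^2$. We fix $\Lambda_2$ so large that \eqref{eq:lower} follows.

\emph{Case (II), $y$ not near $x$.} Again put $t=t_D$, which is comparable to $t_x$. We have
\[
t_y^2\le C(J_y+|\Delta^{\pas}|^2+t^2).
\]
This is clear if $y$ is deep or $t_y=0$, and otherwise $ct_y\le|z_y^{\far}|\le|\Delta^{\pas}|+Ct$. Since $J_x+|\sigma_x:\Delta|\le Ct(t+t_y)$, it follows from \eqref{eq:kappa} and Young's inequality that
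\[
J_y-J_x-\sigma_x:\Delta+\kappa\mathsf p(\Delta)\ge4c_1(t_y^2+|\Delta^{\pas}|^2)-C_1t^2,
\]
with $c_1,C_1>0$ independent of the parameters. As $|\Delta^{g_i}|\le C\delta(t+t_y)$, we can fix $\delta$ so that $\Lambda_2|\mathsf n(\Delta^{g_i})|\le c_1(t^2+t_y^2)$. We then choose $\Lambda_1$, $\eps$ and $\ell$ in turn, so that
\[
\Lambda_1=4(C_1+2c_1),\qquad\Lambda_1\eps^2\mu^2\le c_1,\qquad(C_1+2c_1)\mu^{2-2\ell}\le c_1.
\]

We have $z_x^{f_i}=t\,\Id$ and $z_y^{f_i}=\theta t\,\nabla f_i(Y)$ for some $Y$. Here either $\theta=0$, or $\theta t=t_{D'}\le\mu t_y$ for a cell $D'$ whose level is congruent to $m_D$ modulo $\ell$. In the latter case the two levels differ, because $y$ is not near $x$. So either $\theta\le\frac12$ or $\theta\ge\mu^\ell$, and we apply Lemma \ref{lem:switch}.
\begin{itemize}
\item If $\theta\le\frac12$, then $\Lambda_1\mathsf m(\Delta^{f_i})\ge(C_1+2c_1)t^2$.
\item If $\theta\ge\mu^\ell$, then $\Lambda_1\mathsf m(\Delta^{f_i})\ge-c_1t_y^2$. Also $t\le\mu^{1-\ell}t_y$, so $(C_1+2c_1)t^2\le c_1t_y^2$.
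\end{itemize}
In both cases $R\ge c_1(t^2+t_y^2+|\Delta^{\pas}|^2)$, which proves \eqref{eq:lower}.
\end{proof}

The parameters are now fixed. Let $\widehat K$ be the set of all $z_x$ with $x$ a state, and let $K$ be the closure of $\{z_x:x\in\R^n\setminus\mathcal C\}$.

\begin{lem}\label{lem:manifold}
We have $K\subset\widehat K$, and $K$ satisfies the submanifold hypothesis of Proposition \ref{prop:ext}.
\end{lem}

\begin{proof}
Let $\mathcal Y=\bigcup_k\{|X^k|\le8\}\setminus\mathcal C$. We claim that for each $x\in\mathcal Y$ there is $c_x>0$ such that
\[
|z_y-z_x|\ge c_x\min\{1,|y-x|\}\quad\text{for all }y\in\R^n\setminus\mathcal C.
\]
If $x$ is not outer, use $d\le C_*|\Delta|$ in case (II), together with Lemma \ref{lem:local}(b) when $D'\ne D$. If $x$ is outer, use Lemma \ref{lem:basic}(c) when $y$ is not deep, and $t_y\le d\le C_*|\Delta|$ when it is. This proves the claim. Hence, near $z_x$, the set $K$ is the image of a small ball about $x$ under the smooth embedding $y\mapsto z_y$. On this image $J$ and $\sigma$ are smooth.

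Next, $|z_x|\ge ct_k$ in the $k$th collar, and $|z_x|\ge t_D$ on $E_D$ because of the switches. Only finitely many cells lie below any given level. So $x\mapsto z_x$ is proper on $\mathcal Y$, and the image of $\mathcal Y$ is closed.

Let $w\in K$ lie outside this image. Near $w$, the set $K$ consists of limits of values $z_y$ with $y\notin\mathcal Y$. Such values vanish outside the far-field rows and satisfy $z_y^{\far}\in L\times L$. By Lemma \ref{lem:basic}(c) they also satisfy $|z_y^{\far}-z_x^{\far}|\ge2c_0t_x$ for all collar points $x$. Since $t_x\ge1$ whenever $t_x\neq0$, the open ball of radius $c_0$ about $w^{\far}$ in $L\times L$ consists of virtual states. This ball gives the required $\mathcal M$, and on it $J=0$ and $\sigma=0$.
\end{proof}

\subsection{A Hardy--Korn inequality}

Choose $\vartheta_\tau\in\CC_c^\infty(\B_{R_\tau+1/2})$ with $0\le\vartheta_\tau\le1$ and $\vartheta_\tau=1$ on $\B_{R_\tau}$. The function $\vartheta_\tau-\sum_\pm\vartheta_1\circ\psi_\pm$ is non-negative and compactly supported in $E_\tau$. Write it as $\sum_{i\in I_\tau}\phi_i$ with $0\le\phi_i\in\CC_c^\infty(B_i\cap E_\tau)$, and put
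\[
\mathcal N_x=\kappa\mathsf p+\sum_D\sum_{i\in I_\tau}\phi_i(X_D(x))\,\mathcal N_{D,i}.
\]
At virtual states put $\mathcal N_x=\kappa\mathsf p$. The coefficients telescope to $\sum_k\vartheta_0(X^k)$, which equals $1$ unless $x$ is outer. So $\mathcal N_x$ is a convex combination of null Lagrangians admissible at $x$.

Because of the probes, the matrices $\partial_k\nabla\widehat U_\tau(X)$, $1\le k\le n$, are linearly independent for $X\in\overline{E_\tau}$. Let $\Pi_\tau(X)$ be the orthogonal projection onto the complement of their span. For $x\in E_D$ and $z\in\M$, let $\Pi_D(x)z$ be the result of applying $\Pi_\tau(X_D(x))$ to the rows of $z$ in copies $m_D$ and $m_D+1$. Then
\begin{equation}\label{eq:curv}
t_D|\Pi_D(x)(z_y-z_x)|\le C_*|z_y-z_x|^2\qquad\text{for }x\in E_D\text{ and all states }y.
\end{equation}
To see this, choose $i$ with $X_D(x)\in B_i$ and use $d\le C_*|\Delta|$. If $y$ is not near $x$, then $t_D\le C_*|\Delta|$. If $y$ is near $x$, then Taylor's theorem bounds the left-hand side by $C_*t_D^2|X-Y|^2$.

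\begin{prop}\label{prop:hardy}
For each $\gamma>0$ there is $A>0$ such that, for all $\xi\in\WW^{1,2}_0(\Omega,\R^N)$,
\[
\Big|\int_\Omega\mathcal N_x(\nabla\xi)\dd x\Big|\le\gamma\int_\Omega|\nabla\xi|^2\dd x+A\sum_D|E_D|\Big(\fint_{E_D}|\Pi_D\nabla\xi|\dd x\Big)^2.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the kernel.} Let $\mathcal V$ be the space of vector fields $V(X)=a+\beta X$ with $a\in\R^n$ and $\beta\in\R$. We give it the norm $\|V\|^2=|V(o_+)|^2+|V(o_-)|^2$, and note that $\|V\|^2\ge2|V(0)|^2$. For a map $h$ put $\mathcal D_Vh=V_k\partial_kh-\beta h$, so that $\nabla\mathcal D_Vh=V_k\partial_k\nabla h$.

We claim that the solutions $v\in\WW^{1,2}(E_\tau,\R^{2N_0})$ of $\Pi_\tau\nabla v=0$ form the finite-dimensional space
\[
\mathcal K_\tau=\{\mathrm{const}+\mathcal D_V\widehat U_\tau:V\in\mathcal V\}.
\]
A solution satisfies $\nabla v=V_k\partial_k\nabla\widehat U_\tau$ for some $V\in\LL^2(E_\tau,\R^n)$. In $B_i\cap E_\tau$ the rows of the $i$th probe read $\partial_jv^{ab}=\delta_{ja}V_b+\delta_{jb}V_a$. For $j\ne l$, commuting the derivatives of $v^{jj}$ and of $v^{jl}$ gives $\partial_lV_j=0$ and $\partial_lV_l=\partial_jV_j$, without summation. Since $n\ge2$ and $E_\tau$ is connected, it follows that $V\in\mathcal V$. This proves the claim.

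Consequently, for each $\gamma'>0$ there is $C_{\gamma'}$ such that
\begin{equation}\label{eq:ehrling}
\dist_{\LL^2}(v,\mathcal K_\tau)\le\gamma'\|\nabla v\|_{\LL^2(E_\tau)}+C_{\gamma'}\|\Pi_\tau\nabla v\|_{\LL^1(E_\tau)}.
\end{equation}
Otherwise there would be maps $v_j$ of mean zero, at distance $1$ from $\mathcal K_\tau$, bounded in $\WW^{1,2}$, and with $\Pi_\tau\nabla v_j\to0$ in $\LL^1$. By Rellich's theorem a subsequence would converge in $\LL^2$ to an element of $\mathcal K_\tau$, which is absurd.

\emph{Step 2: pinning.} Let $\xi_D(X)$ consist of the components of $|\rho_D|^{n/2}\rho_D^{-1}\xi(x_D+\rho_DX)$ in copies $m_D$ and $m_D+1$. Each point lies in at most two of the sets $E_D$, so
\begin{equation}\label{eq:overlap}
\sum_D\|\nabla\xi_D\|_{\LL^2(E_\tau)}^2\le2\|\nabla\xi\|_{\LL^2}^2.
\end{equation}
Let $c_D+\mathcal D_{V_D}\widehat U_\tau$ be the $\LL^2(E_\tau)$-projection of $\xi_D$ onto $\mathcal K_\tau$, and let $e_D=\dist_{\LL^2}(\xi_D,\mathcal K_\tau)$. By Poincar\'e's inequality $\|V_D\|\le C_*\|\nabla\xi_D\|_{\LL^2}$, and so $\sum\|V_D\|^2<\infty$.

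The annulus $\{\frac32<|X_{D_\pm}|<\frac52\}$ lies in both $E_D$ and $E_{D_\pm}$. On it we therefore have two approximations of the components of $\xi$ in copy $m_D+1$. In the coordinates and normalisation of $D_\pm$ they are, up to constants, $\mathcal D_{V_{D_\pm}}U_1$ and $\mathcal D_{V^\pm}U_1$, where
\[
V^\pm(X)=\mu|\lambda_\pm|^{n/2}\lambda_\pm^{-1}\,V_D(o_\pm+\lambda_\pm X).
\]
The linear map $V\mapsto\mathcal D_VU_1$ is injective modulo constants on this annulus. Hence
\[
|V^\pm(0)-V_{D_\pm}(0)|\le C_*(e_D+e_{D_\pm}).
\]
On the other hand, since $\mu^2\lambda^{n-1}\ge1$,
\[
|V^\pm(0)|^2\ge\mu^2\lambda^{n-2}|V_D(o_\pm)|^2\ge\lambda^{-1}|V_D(o_\pm)|^2.
\]
Combining the last two estimates,
\[
\|V_D\|^2\le\lambda\sum_\pm\|V_{D_\pm}\|^2+C_*\Big(e_D^2+\sum_\pm e_{D_\pm}^2\Big).
\]
We sum over $D$ and absorb the first term on the right, which is finite. This gives $\sum\|V_D\|^2\le C_*\sum e_D^2$, and therefore
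\begin{equation}\label{eq:hardy}
\sum_D\|\xi_D-c_D\|_{\LL^2(E_\tau)}^2\le C_*\sum_De_D^2.
\end{equation}

\emph{Step 3.} We have $\int\mathsf p(\nabla\xi)\dd x=0$. For the other terms we write each minor of $\nabla\xi_D$ as a divergence, and integrate by parts against $\phi_i$. This gives
\[
\Big|\int_\Omega\mathcal N_x(\nabla\xi)\dd x\Big|\le C_*\sum_D\|\xi_D-c_D\|_{\LL^2(E_\tau)}\|\nabla\xi_D\|_{\LL^2(E_\tau)}.
\]
Observe that
\[
\|\Pi_\tau\nabla\xi_D\|_{\LL^1(E_\tau)}^2=|E_\tau|\,|E_D|\Big(\fint_{E_D}|\Pi_D\nabla\xi|\dd x\Big)^2.
\]
The result now follows from \eqref{eq:ehrling}--\eqref{eq:hardy} and Young's inequality, on taking $\gamma'$ small.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c_*$ be as in Proposition \ref{prop:two}, put $\nu=c_*/16$, and let $A$ be given by Proposition \ref{prop:hardy} with $\gamma=\nu/2$. For $T>0$ consider the convex function
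\[
H_T(r)=r^2\quad(0\le r\le T),\qquad H_T(r)=2Tr-T^2\quad(r\ge T).
\]
For a state $x$, and for $\eta>0$ to be chosen, define
\[
S_x(z_x+\zeta)=J_x+\sigma_x:\zeta-\mathcal N_x(\zeta)+A\sum_{D:\,x\in E_D}H_{\eta t_D}\big(|\Pi_D(x)\zeta|\big).
\]
The sum has at most two terms. Each $S_x$ is polyconvex and smooth near $z_x$, and the $S_x'$ are uniformly Lipschitz.

Since $H_T(r)\le2Tr$, Proposition \ref{prop:two} and \eqref{eq:curv} give
\[
J_y-S_x(z_y)\ge(c_*-4A\eta C_*)|z_y-z_x|^2\ge\tfrac12c_*|z_y-z_x|^2,
\]
once $\eta$ is small enough. By Lemma \ref{lem:manifold} we may apply Proposition \ref{prop:ext} with $c=c_*/2$. We obtain $F$ satisfying (a), and such that $F(z_x)=J_x$ and $F\ge S_x+\nu|\cdot-z_x|^2$ for all $x\notin\mathcal C$.

Let $\xi\in\WW^{1,q}_0(\Omega,\R^N)$. By Lemma \ref{lem:basic}(a) we have $\int\sigma:\nabla\xi\dd x=0$, and so
\begin{equation}\label{eq:final}
\mathcal F(u+\xi)-\mathcal F(u)\ge\int_\Omega\nu|\nabla\xi|^2-\mathcal N_x(\nabla\xi)\dd x+A\sum_D\int_{E_D}H_{\eta t_D}\big(|\Pi_D\nabla\xi|\big)\dd x.
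\end{equation}
By H\"older's inequality and \eqref{eq:pin},
\[
\fint_{E_D}|\Pi_D\nabla\xi|\dd x\le|E_D|^{-1/q}\|\nabla\xi\|_{\LL^q}\le Ct_D\|\nabla\xi\|_{\LL^q}.
\]
If $\|\nabla\xi\|_{\LL^q}<\delta_0:=\eta/C$, then this average is at most $\eta t_D$ for every $D$. Jensen's inequality then gives
\[
\int_{E_D}H_{\eta t_D}\big(|\Pi_D\nabla\xi|\big)\dd x\ge|E_D|\Big(\fint_{E_D}|\Pi_D\nabla\xi|\dd x\Big)^2.
\]
Now \eqref{eq:final} and Proposition \ref{prop:hardy} yield (b).

Finally, every neighbourhood of a point of $\Sigma\cup\mathcal C$ contains sets $\widetilde E_D$ of arbitrarily high level. On $X_D^{-1}(B_i)$ some $n$ components of $u$ equal $t_D\rho_D(X_D-o_i)$. So there $|\nabla u|\ge t_D$, and the oscillation of $u$ is at least $c_*\lambda^{(1-n/q)m_D}$. If $n\ge3$ then $q<n$, and this oscillation tends to infinity with $m_D$. With Lemma \ref{lem:basic}(a), this proves (c).
\end{proof}

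\section{Partial regularity under a coercivity condition}

We now prove Theorem \ref{thm:pos}. Throughout this section $F$ satisfies Hypotheses \ref{hyp} and (H3), $u$ is a $\WW^{1,q}$-local minimiser, and $V(t)=t^2+t^p$. Constants may depend on $n,N,p,q,F$ and $\delta_0$.

Rank-one convexity and (H1) give $|F'(z)|\le C(1+|z|^{p-1})$. Hence $u$ satisfies the Euler--Lagrange system, with test maps in $\WW^{1,p}_0$. The key step is a Caccioppoli inequality with a small additive error.

\begin{lem}\label{lem:cacc}
There is $\gamma\in(0,1]$ with the following property. Suppose that $\B_{2r}(x)\Subset\Omega$, $r\le1$ and $\fint_{\B_{2r}(x)}|\nabla u|^p\le M$, and let $a$ be affine with $|\nabla a|\le M$. Then
\[
\fint_{\B_{r/2}(x)}V(|\nabla u-\nabla a|)\dd y\le C_M\fint_{\B_r(x)}V\Big(\frac{|u-a|}r\Big)\dd y+C_Mr^\gamma.
\]
\end{lem}

\begin{proof}
We omit the centre from the notation. For $r/2\le t<s\le r$, let $\eta\in\CC_c^\infty(\B_s)$ be a cut-off with $\eta=1$ on $\B_t$ and $|\nabla\eta|\le C/(s-t)$.

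\emph{Step 1.} Apply (H3) and the Euler--Lagrange system to $\xi=\eta(u-(u)_{\B_r})$. This gives
\begin{align*}
\nu\int_{\B_t}|\nabla u|^p&\le\int_{\B_s}\big(F'(\nabla\xi)-F'(\nabla u)\big):\nabla\xi+K|\B_s|\\
&\le C\int_{\B_s\setminus\B_t}|\nabla u|^p+C\int_{\B_r}\Big(1+\frac{|u-(u)_{\B_r}|^p}{(s-t)^p}\Big).
\end{align*}
This holds on every ball compactly contained in $\Omega$. Hole filling, the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter 6]{Gi} then provide $\eps>0$, independent of the ball, such that
\[
\fint_{\B_r}|\nabla u|^{p+\eps}\le C\Big(1+\fint_{\B_{2r}}|\nabla u|^p\Big)^{1+\eps/p}\le C_M.
\]

\emph{Step 2.} Let $\xi\in\WW_0^{1,p+\eps}(\B_r,\R^N)$ and $\Lambda>0$. We use the Lipschitz truncation of \textsc{Acerbi \& Fusco} \cite{AF84}, in the version with zero boundary values (see \cite[Proposition 2.10]{Ir}). It gives $\xi_\Lambda\in\WW^{1,\infty}_0(\B_r,\R^N)$ with
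\[
|\nabla\xi_\Lambda|\le C\Lambda,\qquad|\{\xi_\Lambda\ne\xi\}|\le C\Lambda^{-p-\eps}\int_{\B_r}|\nabla\xi|^{p+\eps}.
\]
Take $\Lambda=c\,\delta_0r^{-n/q}$ with $c$ so small that $\|\nabla\xi_\Lambda\|_{\LL^q}<\delta_0$. Then $\mathcal F(u)\le\mathcal F(u+\xi_\Lambda)$.

The integrands of $\mathcal F(u+\xi_\Lambda)$ and $\mathcal F(u+\xi)$ agree a.e.\ outside $\{\xi_\Lambda\ne\xi\}$. On this set both are bounded by $C\Lambda^p+C\Lambda^{-\eps}(|\nabla u|^{p+\eps}+|\nabla\xi|^{p+\eps})$. So, with $\gamma=\min\{1,n\eps/q\}$,
\begin{equation}\label{eq:almost}
\mathcal F(u)\le\mathcal F(u+\xi)+Cr^\gamma\int_{\B_r}|\nabla u|^{p+\eps}+|\nabla\xi|^{p+\eps}.
\end{equation}

\emph{Step 3.} We follow \cite{Ev}. We may assume that $w=u-a$ has mean zero on $\B_r$. The shifted integrand
\[
\widetilde F(z)=F(\nabla a+z)-F(\nabla a)-F'(\nabla a):z
\]
satisfies $|\widetilde F(z)|\le C_MV(|z|)$. Use (H2) for $\eta w$, and \eqref{eq:almost} with $\xi=-\eta w$. The error term is bounded by Step 1 and Poincar\'e's inequality, and we obtain
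\begin{align*}
\nu\int_{\B_t}V(|\nabla w|)&\le\int_{\B_s}\Big(\widetilde F(\nabla(\eta w))-\widetilde F(\nabla w)+\widetilde F(\nabla((1-\eta)w))\Big)+C_M\frac{r^{n+\gamma+p+\eps}}{(s-t)^{p+\eps}}\\
&\le C_M\int_{\B_s\setminus\B_t}V(|\nabla w|)+C_M\Big(\frac r{s-t}\Big)^{p+\eps}\Big(\int_{\B_r}V\Big(\frac{|w|}r\Big)+r^{n+\gamma}\Big).
\end{align*}
Hole filling and \cite[Lemma 6.1]{Gi} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Put
\[
\mathrm E(x,r)=\fint_{\B_r(x)}V\big(|\nabla u-(\nabla u)_{\B_r(x)}|\big)\dd y+r^{\gamma/2}.
\]
We claim that for each $M\ge1$ there is $C_M'$ with the following property. For every $\theta\in(0,\frac18)$ there is $\eps_0>0$ such that
\begin{equation}\label{eq:decay}
\mathrm E(x,\theta r)\le(C_M'\theta^2+\theta^{\gamma/2})\,\mathrm E(x,r)
\end{equation}
whenever $\B_r(x)\Subset\Omega$, $|(\nabla u)_{\B_r(x)}|\le M$ and $\mathrm E(x,r)\le\eps_0$.

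Suppose \eqref{eq:decay} fails along balls $\B_{r_j}(x_j)$ with $\lambda_j^2=\mathrm E(x_j,r_j)\to0$. We may assume that the averages $A_j$ of $\nabla u$ converge to some $A$. On $\B_1$ define
\[
v_j(y)=\frac{u(x_j+r_jy)-(u)_{\B_{r_j}(x_j)}-r_jA_jy}{\lambda_jr_j},\qquad\text{so that}\quad\fint_{\B_1}|\nabla v_j|^2+\lambda_j^{p-2}|\nabla v_j|^p\le1.
\]
A subsequence converges to some $v$, weakly in $\WW^{1,2}$ and strongly in $\LL^2$. If $p>2$, then also $\lambda_j^{1-2/p}v_j\to0$ in $\LL^p$, since this sequence is bounded in $\WW^{1,p}$ and tends to zero in $\LL^2$.

For each $\beta>0$ we have
\[
|F'(A_j+z)-F'(A_j)-F''(A_j)z|\le\beta|z|+C_{\beta,M}V(|z|).
\]
Passing to the limit in the Euler--Lagrange system therefore gives $\dv(F''(A)\nabla v)=0$. By (H2) this system is uniformly Legendre--Hadamard elliptic. So the first-order Taylor polynomial $a$ of $v$ at $0$ satisfies $|\nabla a|\le C_M$, and $|v-a|\le C_M\theta^2$ on $\B_{2\theta}$.

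For large $j$ the average of $|\nabla u|^p$ over $\B_{4\theta r_j}(x_j)$ is at most $CM^p$. So Lemma \ref{lem:cacc} applies on $\B_{2\theta r_j}(x_j)$, with the affine map corresponding to $a$, and its constants are independent of $\theta$. Since $r_j^\gamma\le\lambda_j^4$, we find
\[
\limsup_{j\to\infty}\lambda_j^{-2}\fint_{\B_{\theta r_j}(x_j)}V\big(|\nabla u-(\nabla u)_{\B_{\theta r_j}(x_j)}|\big)\dd y\le C_M\theta^2.
\]
This is a contradiction if $C_M'>C_M$, and the claim follows.

Choose $\theta$ so that the factor in \eqref{eq:decay} is at most $\theta^{\gamma/4}$. Suppose $|(\nabla u)_{\B_r(x)}|<M-1$ and $\mathrm E(x,r)$ is small enough. Then \eqref{eq:decay} can be iterated indefinitely, because consecutive averages differ by at most $\theta^{-n}\mathrm E(x,\theta^jr)^{1/2}$. These conditions are open in $x$, so Campanato's criterion shows that $\nabla u$ is H\"older continuous near $x$. They hold, for suitable $M$ and $r$, at every $\LL^p$-Lebesgue point of $\nabla u$.

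Thus $u$ is $\CC^1$ in an open set of full measure. There its difference quotients solve Legendre--Hadamard systems with equicontinuous coefficients. The linear $\LL^r$ theory \cite[Chapter 10]{Gi} then gives $u\in\CC^{1,\alpha}$ for all $\alpha<1$.

It remains to verify (H3) in the two cases. In case (i), for any $\beta>0$ we have $F'(z):z\ge pF(z)-\beta|z|^p-C_\beta$, and (H3) follows from (H2) at $z=0$.

In case (ii) put $f=F-\nu|\cdot|^2$. For each $z$, polyconvexity provides $\Lambda(z)\in\R$ such that
\begin{equation}\label{eq:22}
f(w)\ge f(z)+f'(z):(w-z)+\Lambda(z)\det(w-z)\quad\text{for all }w.
\end{equation}
By (H1), $\Lambda_-=\inf\Lambda$ and $\Lambda_+=\sup\Lambda$ are finite. Using \eqref{eq:22} at two points where these values are nearly attained, we get
\[
f(w)\ge\max\{\Lambda_-\det w,\Lambda_+\det w\}-\nu|w|^2-C\quad\text{for all }w.
\]
Taking $w=0$ in \eqref{eq:22} gives
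\[
f'(z):z\ge f(z)-f(0)+\min\{\Lambda_-\det z,\Lambda_+\det z\}.
\]
Together these yield $F'(z):z\ge\nu|z|^2+(\Lambda_-+\Lambda_+)\det z-C$. Since the determinant is a null Lagrangian, (H3) follows.
\end{proof}

\end{document}
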